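\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hc}[1]{\mathbf{H}^{#1}_{\C}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\mir}{\mathcal{A}}
\newcommand{\teich}{\mathcal{T}}
\DeclareMathOperator{\dev}{dev}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}

\title{Totally geodesic subvarieties of all non-arithmetic Deligne--Mostow ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the totally geodesic complex subvarieties of the non-arithmetic Deligne--Mostow ball quotients, answering a question of Bader, Fisher, Miller and Stover. Each of the fifteen surfaces contains exactly three, five or six totally geodesic curves. At most one of these is not a locus where two cone points collide, and all are commensurable with triangle orbifolds, as Stover suggested. In the threefold, the maximal totally geodesic subvarieties are three surfaces and one curve. We deduce the commensurator of every non-arithmetic Deligne--Mostow lattice. The method is to put on one moduli space the complex hyperbolic structures of two sets of cone angles, only one of which need give a lattice, and to find their common geodesics.
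\end{abstract}

\section{Introduction}\label{sec:intro}

To weights $\mu_1,\dots,\mu_N\in(0,1)$ with sum $2$, Deligne and Mostow \cite{DM86,Mos86} attached a subgroup of $PU(N-3,1)$, and they gave a condition under which it is a lattice. Thurston \cite{Thu} obtained the same groups from flat metrics on the sphere with $N$ cone points. For $N\geq5$ the list is finite. It contains fifteen non-arithmetic lattices in $PU(2,1)$ and one in $PU(3,1)$. By the work of Sauter \cite{Sau}, Deligne and Mostow \cite{DM93}, Kappes and M\"oller \cite{KM} and McMullen \cite{McM}, these form ten commensurability classes.

Bader, Fisher, Miller and Stover \cite{BFMS} and, independently, Baldi and Ullmo \cite{BU} proved that a non-arithmetic ball quotient has finitely many maximal totally geodesic subvarieties. Question 9.5 of \cite{BFMS} asks for a classification of the totally geodesic curves on the non-arithmetic Deligne--Mostow orbifolds. Baldi and Urbanik \cite[Corollary 1.14]{BUr} showed that an algorithm computing them exists; to our knowledge it has not been carried out for any of these lattices. Hu and Zhang \cite{HZ} recently bounded the number of maximal totally geodesic subvarieties of any smooth non-arithmetic ball quotient by a constant times the volume. Stover \cite[Section 1]{Sto} noted that the known curves on the Deligne--Mostow examples are all commensurable with triangle orbifolds, and suggested that this might hold for every curve on them.

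The aim of this paper is to give the complete list. Our setting resembles that of Pasquinelli's construction of fundamental polyhedra \cite{Pas}. She sets up coordinates on the space of cone metrics for arbitrary cone angles, whether or not they give a lattice, and allows moves that change the angles. She then studies one lattice by following several sets of angles at once. Her sets of angles are reorderings of each other. We use reorderings as well, but our main second set of angles is a Galois conjugate of the first. A totally geodesic subvariety has to be linear in both sets of coordinates. The differential equation expressing linearity depends linearly on the weights, so subtracting the two equations leaves an algebraic condition that can be solved by hand.

Section \ref{sec:general} deals with arbitrary cone angles. It describes the coordinates and the moves, and derives the equation of linear submanifolds. For five cone points it shows that a geodesic common to two sets of angles satisfies two linear equations and one cubic equation.

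Section \ref{sec:ourcase} introduces the sixteen lattices and a conjugate set of angles for each. There we prove that totally geodesic subvarieties are linear for the conjugate angles, and we describe two special curves.

Section \ref{sec:main} contains the classification (Theorems \ref{thm:main} and \ref{thm:three}). We deduce Stover's suggestion, and we identify the largest lattice in each of the ten commensurability classes. The proofs of the two theorems close the paper, the case of six cone points being treated last.

Only complex subvarieties are considered. The finiteness theorem of \cite{BFMS} also covers totally real geodesic submanifolds, to which our method does not apply.

\section{The general construction}\label{sec:general}

As in Section 2 of \cite{Pas}, nothing in this section assumes that the cone angles give a lattice. We recall the coordinates and the moves, and then study the submanifolds that are linear in these coordinates.

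\subsection{Configuration space}

Fix $N\geq5$ and put $n=N-3$. A \emph{ball $N$-tuple} is an element $\mu\in(0,1)^N$ with $\sum\mu_j=2$. Write $\theta_j=1-\mu_j$. Let $M$ be the space of $N$ distinct ordered points $x_1,\dots,x_N\in\PP^1$ modulo M\"obius transformations. Its universal cover is the Teichm\"uller space $\teich$.

We use two kinds of representatives for points of $M$. Either all the $x_j$ are finite, or $x_N=\infty$. In both cases $x$ denotes the vector of finite points, sums and products run over the finite points, and $x^r$ is the vector with entries $x_j^r$. The tangent space to the orbit of $x$ is
\[
G_x=\operatorname{span}(1,x,x^2)\quad\text{or}\quad G_x=\operatorname{span}(1,x)
\]
respectively. The multivalued form
\[
\omega_\mu=\prod_j(z-x_j)^{-\mu_j}\,\dd z
\]
defines a flat metric $|\omega_\mu|^2$ on the sphere, with cone angle $2\pi\theta_j$ at $x_j$.

Cut the sphere along a path through the cone points and develop it in the plane. The sides of the resulting polygon are integrals of $\omega_\mu$ between consecutive cone points. Taking $N-2$ independent sides gives a vector $\bt_\mu(x)\in\C^{n+1}$. For $N=5$ this is, up to a linear change, the vector $(t_1,t_2,t_3)$ of \cite{Pas}. The area is a Hermitian form of signature $(1,n)$ in $\bt_\mu$, and projectivising gives a local biholomorphism
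\[
\dev_\mu\colon\teich\longrightarrow\hc n
\]
(see \cite[Section 3]{DM86} and \cite[Section 3]{Thu}). In particular,
\begin{equation}\label{eq:kernel}
(\dd\bt_\mu)^{-1}(\C\,\bt_\mu)=G_x .
\end{equation}
So the same manifold $M$ carries one complex hyperbolic structure for each ball $N$-tuple.

\subsection{Moves}\label{sec:moves}

Following \cite{Pas}, we call any orientation-preserving mapping class $\varphi$ of the sphere with $N$ marked points a \emph{move}, even if it exchanges points with different cone angles. A move acts on $\teich$ and changes the cutting path. The new sides are linear combinations of the old ones, so
\begin{equation}\label{eq:move}
\dev_\mu\circ\,\varphi=A_\varphi\circ\dev_{\mu^\varphi},
\end{equation}
where $A_\varphi$ is a projective transformation and $\mu^\varphi$ is $\mu$ reordered by $\varphi$. The transformations $A_\varphi$ with $\mu^\varphi=\mu$ form the \emph{Deligne--Mostow group} $\Gamma_\mu<PU(n,1)$. Note that we allow all permutations preserving $\mu$. We denote the group of these permutations by $\Sigma$.

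\subsection{Linear submanifolds}

A connected complex submanifold $Y\subset M$ of dimension $m$ is \emph{$\mu$-linear} if $\dev_\mu$ maps it locally into projective subspaces of dimension $m$. When $m=1$ we call it a \emph{$\mu$-geodesic}. Let $\widehat Y$ be the set of representatives of points of $Y$. For a vector $v$ of the same size as $x$, put
\[
Q_\mu(x,v)_i=\sum_{j\neq i}\mu_j\,\frac{(v_i-v_j)^2}{x_i-x_j}.
\]
This expression is linear in $\mu$, and we use it for arbitrary real weights. The next lemma is a form of the Lauricella equations; compare \cite{CHL}, where they are written as a connection.

\begin{lemma}\label{lem:equation}
Let $x(s)$ be a holomorphic path of representatives.
\begin{enumerate}
\item[(a)] If $Y$ is $\mu$-linear and $x(s)\in\widehat Y$, then $\ddot x-Q_\mu(x,\dot x)$ is tangent to $\widehat Y$.
\item[(b)] Suppose that $\dot x\notin G_x$. Then $x(s)$ parametrises a $\mu$-geodesic if and only if $\ddot x-Q_\mu(x,\dot x)\in G_x+\C\dot x$ for all $s$.
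\end{enumerate}
\end{lemma}

\begin{proof}
Write $\bt=\bt_\mu$. Its entries are constant multiples of integrals over Pochhammer loops, so we may differentiate under the integral sign. For $i\neq j$, partial fractions give
\[
(x_i-x_j)\,\partial_i\partial_j\bt=\mu_j\,\partial_i\bt-\mu_i\,\partial_j\bt .
\]
Translation invariance gives $\sum_j\partial_j\bt=0$, so the rows of the Hessian of $\bt$ sum to zero. Hence
\[
\sum_{i,j}v_iv_j\,\partial_i\partial_j\bt=-\sum_{i<j}(v_i-v_j)^2\,\partial_i\partial_j\bt=-\sum_iQ_\mu(x,v)_i\,\partial_i\bt .
\]
Along the path we therefore have
\begin{equation}\label{eq:second}
\ddot\bt=\dd\bt\bigl(\ddot x-Q_\mu(x,\dot x)\bigr).
\end{equation}

In (a), $\bt(\widehat Y)$ lies locally in a vector subspace $W$ of dimension $m+1$, so $\ddot\bt\in W$. By \eqref{eq:kernel}, $(\dd\bt)^{-1}(W)$ is exactly the tangent space of $\widehat Y$, and \eqref{eq:second} gives the claim.

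In (b), the vectors $\bt$ and $\dot\bt$ are independent. Their span is constant if and only if it always contains $\ddot\bt$. By \eqref{eq:kernel} and \eqref{eq:second}, this is the stated condition.
\end{proof}

\begin{lemma}\label{lem:onepoint}
A curve along which only one of the points moves is never a $\mu$-geodesic. Moreover, two ball $N$-tuples $\mu$ and $\nu$ with the same geodesics are equal.
\end{lemma}

\begin{proof}
Take all the points finite, and let $\mathbf e_j$ be the $j$-th basis vector. For real weights $w$ and $i\neq j$ we have $Q_w(x,\mathbf e_j)_i=w_j/(x_i-x_j)$. Suppose that $Q_w(x,\mathbf e_j)\in G_x+\C\mathbf e_j$. Then there is a polynomial $q$ of degree at most $2$ such that $(z-x_j)q(z)-w_j$ vanishes at the $N-1\geq4$ points $x_i$ with $i\neq j$. So it vanishes identically, and $w_j=0$.

For the first claim, apply Lemma \ref{lem:equation}(b) to the path $x_j=s$ and take $w=\mu$. For the second, apply it for both $\mu$ and $\nu$ to a common geodesic tangent to $\mathbf e_j$, subtract, and take $w=\mu-\nu$.
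\end{proof}

\subsection{Five cone points}

For $N=5$, a good choice of representatives reduces the geodesic equation to a single linear condition. In this subsection all five points are finite.

\begin{lemma}\label{lem:normal}
Let $N=5$.
\begin{enumerate}
\item[(a)] Let $Y\subset M$ be a curve which is not contained in a fibre of a map forgetting one point. Near a general point, $Y$ has a parametrisation satisfying
\begin{equation}\label{eq:flow}
\dot x_i=x_i^3+b\,x_i+c\qquad(i=1,\dots,5),
\end{equation}
where $b$ and $c$ are holomorphic functions of $s$ that do not depend on $i$.
\item[(b)] A solution of \eqref{eq:flow} with distinct $x_i$ parametrises a $\mu$-geodesic if and only if $\sum\theta_ix_i=0$ for all $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $P(z)=\prod(z-x_i)$ and $\lambda(v)=\sum v_i/P'(x_i)$. By Lagrange interpolation, $\lambda(v)$ is the coefficient of $z^4$ in the polynomial of degree at most $4$ taking the values $v_i$ at the points $x_i$. Thus
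\begin{equation}\label{eq:lambda}
\ker\lambda=\operatorname{span}(1,x,x^2,x^3),\qquad\lambda(x^4)=1,\qquad\lambda(x^5)=\sum x_i .
\end{equation}

(a) The cotangent space of $M$ at $x$ consists of the quadratic differentials $(\alpha z+\beta)\,\dd z^2/P(z)$. The pairing with $v$ is $\sum v_i(\alpha x_i+\beta)/P'(x_i)$. Up to scale, exactly one of these differentials annihilates the tangent line of $Y$. Its divisor is $y-\sum x_i$ for a point $y\in\PP^1$, which depends holomorphically on the point of $Y$.

If $y=x_j$ identically, the differential has no pole at $x_j$. It is then pulled back under the map forgetting $x_j$, and $Y$ lies in a fibre of that map. So near a general point $y$ differs from all the $x_i$, and we may choose representatives with $y=\infty$. Then $\alpha=0$ and $\lambda(\dot x)=0$. Hence $\dot x_i=R(x_i)$ for a polynomial $R$ of degree at most $3$, and the degree is $3$ because $\dot x\notin G_x$. A change of parameter makes $R$ monic, and a translation depending on $s$ removes its quadratic term.

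(b) Let $R(z)=z^3+bz+c$. We have $\dot x\notin G_x$ and $G_x+\C\dot x=\ker\lambda$. Modulo $\ker\lambda$,
\[
\ddot x=R'(x)R(x)+\dot b\,x+\dot c\equiv3x^5 .
\]
The quotient $(R(z)-R(x_j))^2/(z-x_j)$ is a polynomial which vanishes at $z=x_j$ and has leading terms $z^5+x_jz^4$. Since $\sum\mu_j=2$, this gives
\[
Q_\mu(x,\dot x)\equiv2x^5+\Bigl(\sum\mu_jx_j\Bigr)x^4 .
\]
By \eqref{eq:lambda}, $\lambda\bigl(\ddot x-Q_\mu(x,\dot x)\bigr)=\sum(1-\mu_j)x_j$. Now apply Lemma \ref{lem:equation}(b).
\end{proof}

The normal form \eqref{eq:flow} does not depend on $\mu$, so we can use it for two sets of angles at once.

\begin{prop}\label{prop:common}
Let $\mu$ and $\nu$ be ball $5$-tuples and put $\delta=\mu-\nu$. If $Y$ is both a $\mu$-geodesic and a $\nu$-geodesic, then all points of some non-empty open subset of $Y$ have a representative $x\in\C^5$ with
\begin{equation}\label{eq:three}
\sum\theta_ix_i=0,\qquad\sum\delta_ix_i=0,\qquad\sum\delta_ix_i^3=0 .
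\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lem:onepoint}, $Y$ is not contained in a fibre of a forgetful map. Parametrise it as in \eqref{eq:flow}. By Lemma \ref{lem:normal}(b), both $\sum(1-\mu_i)x_i$ and $\sum(1-\nu_i)x_i$ vanish identically. This gives the first two equations. Differentiating the second gives
\[
0=\sum\delta_ix_i^3+b\sum\delta_ix_i+c\sum\delta_i=\sum\delta_ix_i^3 .\qedhere
\]
\end{proof}

\section{The construction in our case}\label{sec:ourcase}

We now specialise to the non-arithmetic lattices. We list them, explain why a second set of cone angles is relevant to them, and describe the two curves which will appear in the classification besides the collision loci.

\subsection{Non-arithmetic lattices}\label{sec:lattices}

The condition of Mostow and Thurston is that, whenever $i\neq j$ and $\mu_i+\mu_j<1$, the number $(1-\mu_i-\mu_j)^{-1}$ is an integer, or a half-integer if $\mu_i=\mu_j$. Under this condition the following facts hold \cite{DM86,Mos86,Thu}.

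\begin{enumerate}
\item[(L1)] The group $\Gamma_\mu$ is a lattice. The quotient $\Gamma_\mu\backslash\hc n$ is the quotient by $\Sigma$ of the space of stable configurations, in which points may collide if their total weight is less than $1$. It is the complement of a finite set in a projective variety.
\item[(L2)] The collision locus is the union of the divisors $L_{ij}=\{x_i=x_j\}$ with $\mu_i+\mu_j<1$. Its preimage $\mir_\mu\subset\hc n$ is a locally finite union of hyperplanes, called \emph{mirrors}, each fixed by a complex reflection in $\Gamma_\mu$. The map $\dev_\mu\colon\teich\to\hc n\setminus\mir_\mu$ is a universal covering.
\item[(L3)] A mirror over $L_{ij}$ is the ball of the $(N-1)$-tuple $\mu'$ obtained by merging $\mu_i$ and $\mu_j$ into $\mu_i+\mu_j$. Its stabiliser acts on it as a lattice commensurable with $\Gamma_{\mu'}$, and the other mirrors cut out $\mir_{\mu'}$. For $N=5$ this lattice is commensurable with a triangle group.
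\end{enumerate}

Table \ref{tab:list} lists the tuples with $N\geq5$ that satisfy the condition and give a non-arithmetic lattice (see \cite{Mos88}, the appendix of \cite{Thu}, and \cite{KM}). Here $d$ is the common denominator of the weights. In each row we have chosen an integer $k$ prime to $d$ such that the fractional parts $\nu_j=\{k\mu_j\}$ form a ball tuple $\nu\neq\mu$. The last column gives $\delta=\mu-\nu$ up to a non-zero factor.

\begin{table}[ht]
\centering
\begin{tabular}{rrlrll}
\toprule
Row & $d$ & $d\mu$ & $k$ & $d\nu$ & Direction of $\delta$\\
\midrule
1 & 12 & $(3,3,3,7,8)$ & 5 & $(3,3,3,11,4)$ & $(0,0,0,1,-1)$\\
2 & 12 & $(3,3,6,5,7)$ & 5 & $(3,3,6,1,11)$ & $(0,0,0,1,-1)$\\
3 & 12 & $(4,4,4,5,7)$ & 7 & $(4,4,4,11,1)$ & $(0,0,0,1,-1)$\\
4 & 20 & $(5,5,5,11,14)$ & 9 & $(5,5,5,19,6)$ & $(0,0,0,1,-1)$\\
5 & 20 & $(6,6,6,9,13)$ & 11 & $(6,6,6,19,3)$ & $(0,0,0,1,-1)$\\
6 & 24 & $(4,4,4,17,19)$ & 7 & $(4,4,4,23,13)$ & $(0,0,0,1,-1)$\\
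7 & 30 & $(5,5,5,22,23)$ & 13 & $(5,5,5,16,29)$ & $(0,0,0,1,-1)$\\
8 & 42 & $(7,7,7,29,34)$ & 13 & $(7,7,7,41,22)$ & $(0,0,0,1,-1)$\\
9 & 18 & $(7,7,7,2,13)$ & 11 & $(5,5,5,4,17)$ & $(1,1,1,-1,-2)$\\
\midrule
10 & 12 & $(4,4,5,5,6)$ & 5 & $(8,8,1,1,6)$ & $(1,1,-1,-1,0)$\\
11 & 20 & $(6,6,9,9,10)$ & 17 & $(2,2,13,13,10)$ & $(1,1,-1,-1,0)$\\
12 & 18 & $(7,7,7,7,8)$ & 11 & $(5,5,5,5,16)$ & $(1,1,1,1,-4)$\\
13 & 15 & $(6,6,6,4,8)$ & 13 & $(3,3,3,7,14)$ & $(1,1,1,-1,-2)$\\
14 & 24 & $(9,9,9,7,14)$ & 7 & $(15,15,15,1,2)$ & $(1,1,1,-1,-2)$\\
15 & 42 & $(15,15,15,13,26)$ & 37 & $(9,9,9,19,38)$ & $(1,1,1,-1,-2)$\\
\midrule
16 & 12 & $(3,3,3,3,5,7)$ & 5 & $(3,3,3,3,1,11)$ & $(0,0,0,0,1,-1)$\\
\bottomrule
\end{tabular}
\caption{The non-arithmetic lattices and their conjugate weights.}\label{tab:list}
\end{table}

By \cite{Sau,DM93}, rows 10, 11, 12, 13, 14, 15 are commensurable, up to conjugation, with rows 1, 4, 9, 7, 6, 8 respectively. There are four further non-arithmetic lattices $\Gamma_\mu<PU(2,1)$, whose weights do not satisfy the condition above. Each is commensurable with a lattice in the table (see \cite{Mos88,Sau} and the complete list in \cite{YZ}).

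A \emph{subball} is a non-empty intersection of $\hc n$ with a projective subspace of dimension $m$, where $1\leq m<n$. We call it \emph{closed} if its $\Gamma_\mu$-translates form a locally finite family. The images of the closed subballs are the \emph{totally geodesic subvarieties} of $\Gamma_\mu\backslash\hc n$. They are the properly immersed, finite volume, complex totally geodesic subspaces studied in \cite{BFMS,BU}. The set of closed subballs depends only on the commensurability class of the lattice. So the table also accounts for the four further lattices.

\subsection{Conjugate cone angles}

The period maps of the conjugate weights form the modular embedding of Cohen and Wolfart \cite{CW}, and the corresponding cone manifolds are studied in \cite{KM,McM}. The next proposition is a concrete case of the Hodge-theoretic description of totally geodesic subvarieties by Baldi and Ullmo \cite{BU}. Close variants are in \cite[Section 3]{Sto} and in \cite[Section 2]{HZ}, which also argues with a central idempotent. We give a direct proof.

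\begin{prop}\label{prop:conjugate}
Let $\mu$ and $\nu$ be as in a row of Table \ref{tab:list}, and let $B$ be a closed subball of dimension $m$ not contained in $\mir_\mu$. Let $Y$ be the smooth locus of an irreducible component of the set of points of $M$ lying over the image of $B$. Then $Y$ is both $\mu$-linear and $\nu$-linear.
\end{prop}

\begin{proof}
It is $\mu$-linear of dimension $m$ by definition. The image of $B$ is a closed analytic subvariety of positive dimension. By (L1) and the theorems of Remmert--Stein and Chow, it is algebraic. So $Y$ is a smooth connected quasi-projective variety.

Normalise $x_1=0$, $x_2=1$, $x_N=\infty$, and consider over $Y$ the family of smooth projective curves with equation $w^d=\prod_{j<N}(z-x_j)^{d\mu_j}$. Let $\zeta=e^{2\pi i/d}$. Let $V_r$ be the local subsystem of their first complex cohomology on which $w\mapsto\zeta w$ acts by $\zeta^{-r}$. We use the following facts from \cite[Sections 2 and 3]{DM86}.
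\begin{itemize}
\item The local systems $V_1$ and $V_k$ have rank $N-2$, with $V_1^{1,0}=\C\omega_\mu$ and $V_k^{1,0}=\C\omega_\nu$.
\item The Hermitian intersection form is flat. It is positive on $V^{1,0}$ and negative on the orthogonal complement, which is $V^{0,1}$.
\item In flat frames, the maps $[\omega_\mu]$ and $[\omega_\nu]$ are $\dev_\mu$ and $\dev_\nu$.
\end{itemize}
We also use the theorem of the fixed part: for a polarised variation of Hodge structure over a smooth quasi-projective variety, the Hodge components of a global flat section are flat (\cite[4.1.2]{Del}, \cite[Theorem 7.22]{Sch}). Let $h$ be the projection onto $V^{1,0}$ along $V^{0,1}$. The theorem says that if $f$ is a flat endomorphism of $V_1$ or $V_k$, then $hf(1-h)$, $(1-h)fh$ and $hfh+(1-h)f(1-h)$ are flat.

Since $Y$ is $\mu$-linear, the nearby values of $\omega_\mu$ span a local subsystem $W\subset V_1$ of rank $m+1$. We have $V_1=W\oplus W^\perp$ and $W^\perp\subset V_1^{0,1}$. We claim that every flat map $f\colon W\to W^\perp$ vanishes. Extend $f$ by zero on $W^\perp$. Then $hf=0$, so $fh$ and $f(1-h)$ are flat. The map $f(1-h)$ kills $\omega_\mu(y)$ for all $y$ near a given point, and these vectors span $W$. The map $fh$ kills the hyperplanes $W\cap\omega_\mu(y)^\perp$, which are not all equal and so also span $W$. Thus $f=0$. Taking adjoints, every flat map $W^\perp\to W$ vanishes too. Hence the projection onto $W$ commutes with all flat endomorphisms of $V_1$.

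Let $\sigma$ be an automorphism of $\C$ with $\sigma(\zeta)=\zeta^k$. Acting on the coefficients of cohomology, it gives a flat semilinear bijection $V_1\to V_k$. So the projection $e$ onto $\sigma W$ along $\sigma W^\perp$ commutes with all flat endomorphisms of $V_k$. In particular it commutes with
\[
he-eh=he(1-h)-(1-h)eh .
\]
Thus $he-eh$ is block diagonal for the decomposition $\sigma W\oplus\sigma W^\perp$. As a commutator with the projection $e$, it has zero diagonal blocks. Therefore $he=eh$, and $e$ preserves the line $\C\omega_\nu$.

It follows that $\omega_\nu$ lies in $\sigma W$ or in $\sigma W^\perp$, and in the same one at all points because $Y$ is connected. The first has rank $m+1$. The second has rank $N-3-m$, which is at most $m+1$ since $N\leq6$. As $\dev_\nu$ is an immersion, $Y$ is $\nu$-linear.
\end{proof}

\subsection{Two special curves}\label{sec:curves}

Let $S\subset M$ be the curve of configurations
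\[
(\xi,-\xi,\eta,-\eta,0)\quad\text{if }N=5,\qquad(\xi,-\xi,\eta,-\eta,0,\infty)\quad\text{if }N=6 .
\]
For $N=5$, let $K\subset M$ be the curve of configurations $(x_1,x_2,x_3,0,\infty)$ with
\[
(x_1+x_2+x_3)^3=27\,x_1x_2x_3 .
\]
Both are irreducible. For $K$, this is because the cubic is the image of the line $y_1+y_2+y_3=0$ under $x_i=y_i^3$.

\begin{lemma}\label{lem:S}
If $\mu_1=\mu_2$ and $\mu_3=\mu_4$, then $S$ is a $\mu$-geodesic.
\end{lemma}

\begin{proof}
The permutation $(12)(34)$ acts on $M$ as a holomorphic isometry, by \eqref{eq:move}. A M\"obius transformation inducing this permutation on a configuration is an involution, so it is conjugate to $z\mapsto-z$. Hence the fixed set of the isometry is $S$, which is therefore totally geodesic.
\end{proof}

\begin{lemma}\label{lem:K}
Every configuration $(x_1,x_2,x_3,5,-4)$ with
\begin{equation}\label{eq:sums}
x_1+x_2+x_3=x_1^3+x_2^3+x_3^3=-3
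\end{equation}
lies on $K$. If $\mu_1=\mu_2=\mu_3$ and $\mu_5=2\mu_4$, then $K$ is a $\mu$-geodesic.
\end{lemma}

\begin{proof}
The monic cubics whose roots sum to $-3$ are $(z+1)^3-uz-u'$. By Newton's identities, the cubes of the roots sum to $-3-9u+3u'$. So \eqref{eq:sums} says that $x_1,x_2,x_3$ are the roots of
\[
g_u(z)=(z+1)^3-u(z+3)
\]
for some $u$. We have $g_{27}=(z-5)(z+4)^2$, so $u\neq27$. The coordinate $Z=(z-5)/(z+4)$ sends $5$ to $0$ and $-4$ to $\infty$, and
\[
\frac{g_u(z)}{(z+4)^3}=\Bigl(1-\frac u{27}\Bigr)\frac{(Z+2)^3}{27}+\frac u{27}\,Z .
\]
In this coordinate the three roots have sum $-6$ and product $-8$. Hence the configuration lies on $K$.

Now put $F(z)=(z+1)^3/(z+3)$ and $R(z)=(z-5)(z+4)(z+1)=z^3-21z-20$. Then
\[
\frac{F'(z)}{F(z)}\,R(z)=\frac{2(z+4)^2(z-5)}{z+3}=2\bigl(F(z)-27\bigr).
\]
Start from the roots of $g_u$ for a general $u$, together with $x_4=5$ and $x_5=-4$, and let all five points move by $\dot z=R(z)$. This is a solution of \eqref{eq:flow} along which $x_4$ and $x_5$ are constant. The three values $F(x_1),F(x_2),F(x_3)$ start equal and satisfy the same equation $\dot F=2F(F-27)$, so they stay equal. Thus \eqref{eq:sums} holds along the path, which stays in $K$. Finally $\sum\mu_j=3\mu_1+3\mu_4=2$, so
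\[
\sum\theta_ix_i=-3(1-\mu_1)+5(1-\mu_4)-4(1-2\mu_4)=3\mu_1+3\mu_4-2=0 .
\]
By Lemma \ref{lem:normal}(b), an open piece of $K$ is a $\mu$-geodesic. Since $K$ is irreducible, so is all of it.
\end{proof}

Lemma \ref{lem:S} applies to rows 10, 11, 12 and 16, and Lemma \ref{lem:K} to rows 13, 14 and 15. In these cases, consider the closure of the image of $S$ or $K$ in $\Gamma_\mu\backslash\hc n$. It is an irreducible algebraic curve. Its preimage in $\hc n$ is an analytic curve containing an open piece of a complex line. That line and its translates are then irreducible components of the preimage, so they form a locally finite family. We thus obtain a totally geodesic curve in the quotient, which we again denote by $S$ or $K$.

\section{Main theorem}\label{sec:main}

In this section we show that the collision loci and the two curves above account for everything. We first state the results and draw their consequences. The proofs are in Sections \ref{sec:five} and \ref{sec:six}.

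\subsection{The classification}

\begin{theo}\label{thm:main}
Let $\Gamma_\mu<PU(2,1)$ be one of the lattices in rows 1--15 of Table \ref{tab:list}. The totally geodesic curves of $\Gamma_\mu\backslash\hc2$ are exactly the following.
\begin{center}
\upshape
\begin{tabular}{lllc}
\toprule
Rows & Collision loci & Other curve & Total\\
\midrule
1, 3--8 & $L_{12},L_{14},L_{15}$ & none & 3\\
2 & $L_{12},L_{13},L_{14},L_{15},L_{34}$ & none & 5\\
9 & $L_{12},L_{14},L_{45}$ & none & 3\\
10, 11 & $L_{12},L_{13},L_{15},L_{34},L_{35}$ & $S$ & 6\\
12 & $L_{12},L_{15}$ & $S$ & 3\\
13--15 & $L_{12},L_{14},L_{15},L_{45}$ & $K$ & 5\\
\bottomrule
\end{tabular}
\end{center}
\end{theo}

\begin{theo}\label{thm:three}
Let $\mu=(3,3,3,3,5,7)/12$. The totally geodesic surfaces of $\Gamma_\mu\backslash\hc3$ are $L_{12}$, $L_{15}$ and $L_{16}$. The only totally geodesic curve contained in none of them is $S$. Every closed complex line in a mirror over $L_{12}$ or $L_{15}$ is the intersection of two mirrors.
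\end{theo}

The mirrors over $L_{16}$ correspond to the tuple $(3,3,3,5,10)/12$, whose lattice is arithmetic. The totally geodesic curves in $L_{16}$ are therefore those of an arithmetic surface. As is well known, there are infinitely many, given by the complex lines defined over $\Q(e^{2\pi i/12})$.

The first consequence confirms the suggestion made in \cite{Sto}.

\begin{cor}\label{cor:triangle}
Let $\Gamma<PU(2,1)$ be commensurable with a non-arithmetic Deligne--Mostow lattice. Every closed complex line for $\Gamma$ is fixed by a complex reflection in the commensurator of $\Gamma$. Its stabiliser acts on it as a group commensurable with a triangle group.
\end{cor}

\begin{proof}
Both claims depend only on the commensurability class, so we may take $\Gamma=\Gamma_\mu$ with $\mu$ in rows 1--9. By Theorem \ref{thm:main} every closed line is then a mirror, and (L2) and (L3) apply.
\end{proof}

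\subsection{Commensurators}

The classification shows that, in ten of the rows, the arrangement of mirrors is an invariant of the commensurability class. Together with the moves, this determines the commensurator. We need the theorem of Royden and Earle--Kra \cite{Roy,EK}: for $N\geq5$, every biholomorphic automorphism of $\teich$ is induced by a mapping class, that is, by a move.

\begin{cor}\label{cor:commensurator}
If $\mu$ is in one of the rows 1--9 or 16, then $\Gamma_\mu$ is its own commensurator in $PU(n,1)$. In particular it contains every lattice commensurable with it. No two of these ten lattices are commensurable, even after conjugation.
\end{cor}

The last sentence is due to Kappes and M\"oller \cite{KM} and McMullen \cite{McM}, and the argument below gives a different proof of it. By the commensurabilities recalled in Section \ref{sec:lattices}, the corollary gives the commensurator of every non-arithmetic Deligne--Mostow lattice.

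\begin{proof}
Let $\mu$ and $\mu'$ be tuples of the same length from these rows. Suppose that $g\Gamma_\mu g^{-1}$ is commensurable with $\Gamma_{\mu'}$ for some $g\in PU(n,1)$. By Theorems \ref{thm:main} and \ref{thm:three}, $\mir_\mu$ is the union of all closed hyperplanes for $\Gamma_\mu$, and likewise for $\mu'$. Hence $g\mir_\mu=\mir_{\mu'}$.

By (L2), $g$ lifts to a biholomorphic automorphism $\varphi$ of $\teich$, with $g\circ\dev_\mu=\dev_{\mu'}\circ\,\varphi$. This automorphism is a move, so \eqref{eq:move} gives
\[
g\circ\dev_\mu=A_\varphi\circ\dev_{(\mu')^\varphi}.
\]
The tuples $\mu$ and $(\mu')^\varphi$ thus have the same geodesics, and they are equal by Lemma \ref{lem:onepoint}. So $\mu'$ is a reordering of $\mu$, and the two come from the same row. Then $\mu'=\mu$ and $\mu^\varphi=\mu$, whence $g=A_\varphi\in\Gamma_\mu$.
\end{proof}

\subsection{The case of five cone points}\label{sec:five}

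\begin{proof}[Proof of Theorem \ref{thm:main}]
The mirrors are closed by (L2). The second column of the table lists the $\Sigma$-orbits of pairs with $\mu_i+\mu_j<1$, and so it lists the images of the mirrors. The curves in the third column are totally geodesic by Section \ref{sec:curves}.

Let $B$ be a closed line which is not a mirror, and let $Y$ be as in Proposition \ref{prop:conjugate}. By Proposition \ref{prop:common}, every point of some non-empty open subset of $Y$ is represented by five \emph{distinct} complex numbers satisfying \eqref{eq:three}. We solve these equations row by row.

We will use twice the following remark. If $a_1+a_2+a_3+a_4=0$, then
\[
a_1^3+a_2^3+a_3^3+a_4^3=-3(a_1+a_2)(a_1+a_3)(a_2+a_3).
\]
So four numbers whose sum and sum of cubes both vanish split into two opposite pairs.

\medskip\noindent\textbf{Rows 1--8.} The second equation of \eqref{eq:three} is $x_4=x_5$. There is no solution.

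\medskip\noindent\textbf{Rows 10 and 11.} The second equation is $x_1+x_2=x_3+x_4$. Call this common value $a$. The third equation becomes $a(x_1x_2-x_3x_4)=0$. If $a\neq0$, then $\{x_1,x_2\}=\{x_3,x_4\}$, which is impossible. So $a=0$. Since $\theta_1=\theta_2$ and $\theta_3=\theta_4$, the first equation gives $x_5=0$. The configuration lies on $S$.

\medskip\noindent\textbf{Row 12.} The second equation is $x_1+x_2+x_3+x_4=4x_5$. The first then reads $(4\theta_1+\theta_5)x_5=3x_5=0$. So $x_5=0$, and $x_1,\dots,x_4$ have sum zero and, by the third equation, sum of cubes zero. They split into two opposite pairs. The configuration lies on a $\Sigma$-translate of $S$.

\medskip\noindent\textbf{Rows 9 and 13--15.} The last two equations are
\begin{equation}\label{eq:last}
x_1+x_2+x_3=x_4+2x_5,\qquad x_1^3+x_2^3+x_3^3=x_4^3+2x_5^3 .
\end{equation}
The first equation then becomes
\[
(\theta_1+\theta_4)\,x_4+(2\theta_1+\theta_5)\,x_5=0 .
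\]

In row 9 both coefficients equal $3/2$, so $x_5=-x_4$. By \eqref{eq:last}, the numbers $x_1,\dots,x_4$ have sum zero and sum of cubes zero. One of $x_1,x_2,x_3$ is therefore $-x_4=x_5$. There is no solution.

In rows 13--15 we have $\mu_1+\mu_4=2/3$ and $\mu_5=2\mu_4$, so the coefficients are $4/3$ and $5/3$. Since $x_4\neq x_5$, we can rescale so that $x_4=5$ and $x_5=-4$. Then \eqref{eq:last} is exactly \eqref{eq:sums}, and the configuration lies on $K$ by Lemma \ref{lem:K}.

\medskip
Thus $B$ does not exist in rows 1--9. In the other rows its image is an irreducible curve sharing an open piece with $S$ or $K$, and so it is equal to that curve.
\end{proof}

\subsection{The case of six cone points}\label{sec:six}

The normal form \eqref{eq:flow} is special to five points. In row 16 we use instead the fact that $\mu$ and $\nu$ differ only in the last two weights.

\begin{proof}[Proof of Theorem \ref{thm:three}]
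The pairs with $\mu_i+\mu_j<1$ form three $\Sigma$-orbits, giving $L_{12}$, $L_{15}$ and $L_{16}$. The curve $S$ is totally geodesic by Section \ref{sec:curves}, and it is not contained in the collision locus.

Let $B$ be a closed subball of dimension $m\in\{1,2\}$ not contained in $\mir_\mu$, and let $Y$ be as in Proposition \ref{prop:conjugate}. We must show that $m=1$ and that $Y$ lies in a $\Sigma$-translate of $S$. Use representatives with $x_6=\infty$, and work at points $x\in\widehat Y$ with $x_5=0$. Define $\ell\colon\C^5\to\C^4$ by
\[
\ell(u)_i=\frac{u_i-u_5}{x_i}\qquad(i=1,\dots,4).
\]
The kernel of $\ell$ consists of the translations, which are tangent to $\widehat Y$. So $E_x=\ell(T_x\widehat Y)$ has dimension $m+1$. It contains $\ell(x)=(1,1,1,1)$.

Let $w\in E_x$, and write $w=\ell(v)$ with $v$ tangent to $\widehat Y$ and $v_5=0$. Apply Lemma \ref{lem:equation}(a), for both $\mu$ and $\nu$, to a path in $\widehat Y$ with initial velocity $v$. Subtracting, we find that $Q_\delta(x,v)$ is tangent to $\widehat Y$. Among the finite points, only $x_5$ has $\delta_j\neq0$. Hence $Q_\delta(x,v)_5=0$ and $Q_\delta(x,v)_i=\delta_5v_i^2/x_i$ for $i\leq4$. In other words,
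\[
\ell\bigl(Q_\delta(x,v)\bigr)=\delta_5\,(w_1^2,w_2^2,w_3^2,w_4^2).
\]
So $E_x$ is closed under squaring, and by polarisation it is a unital subalgebra of $\C^4$. It therefore consists of the vectors that are constant on the blocks of a partition of $\{1,2,3,4\}$ into $m+1$ blocks. By continuity, the partition is locally constant.

It follows that $x_i/x_j$ is locally constant on $Y$ whenever $i$ and $j$ lie in the same block. By a dimension count, these equations define $Y$ locally. Fix a point $(a_1,a_2,a_3,a_4,0)\in\widehat Y$ and a block $I$. For small $s$, the path
\[
x_i=e^sa_i\quad(i\in I),\qquad x_j=a_j\quad(j\notin I),\qquad x_5=0
\]
then lies in $\widehat Y$. Along it, for $j\leq4$ with $j\notin I$, we have $\ddot x_j=\ddot x_5=0$ and
\[
Q_\mu(x,\dot x)_j=\sum_{i\in I}\frac{\mu_ix_i^2}{x_j-x_i},\qquad Q_\mu(x,\dot x)_5=-\sum_{i\in I}\mu_ix_i .
\]
Consequently
\[
\ell\bigl(\ddot x-Q_\mu(x,\dot x)\bigr)_j=-\sum_{i\in I}\frac{\mu_i\,e^sa_i}{a_j-e^sa_i}.
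\]
This is a rational function of $e^s$, whose set of poles is $\{a_j/a_i: i\in I\}$. By Lemma \ref{lem:equation}(a) it depends only on the block of $j$. So if $j$ and $j'$ lie in the same block, different from $I$, then
\begin{equation}\label{eq:poles}
\{a_j/a_i: i\in I\}=\{a_{j'}/a_i: i\in I\}.
\end{equation}

Suppose that some block $I$ has a single element. The other three indices lie in at most two blocks, so two of them share a block. Then \eqref{eq:poles} gives $a_j=a_{j'}$ with $j\neq j'$, which is impossible.

Hence there are two blocks $\{i,i'\}$ and $\{j,j'\}$, and $m=1$. Since $a_j\neq a_{j'}$, equation \eqref{eq:poles} forces $a_j/a_i=a_{j'}/a_{i'}$ and $a_j/a_{i'}=a_{j'}/a_i$. Thus
\[
\frac{a_j}{a_{j'}}=\frac{a_i}{a_{i'}}=\frac{a_{i'}}{a_i},
\]
and this common value is $-1$. So $Y$ lies in a $\Sigma$-translate of $S$, which proves the first two assertions.

Finally, a closed line in a mirror is also closed for the stabiliser of that mirror. By (L3), the mirrors over $L_{12}$ and $L_{15}$ correspond to the tuples $(6,3,3,5,7)/12$ and $(3,3,3,8,7)/12$. Up to order, these are rows 2 and 1 of Table \ref{tab:list}. By Theorem \ref{thm:main}, their only closed lines are their own mirrors, and by (L3) these are cut out by other mirrors of $\Gamma_\mu$.
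\end{proof}

\end{document}
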